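\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{claim}[lemma]{Claim}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\Rad}{\mathrm{Rad}}
\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\diam}{diam}

\title{TSP with Many Depots: Breaking Factor Two by MST Shortening}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In multi-depot TSP, salespeople based at different points of a metric must
together visit every point and return home. Doubling a spanning forest gives a
2-approximation. It has been open whether a smaller constant is achievable in
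polynomial time when the number of depots is part of the input.

We answer this question with a deterministic approximation ratio of
$1+\ln2+\eps<1.694$. The same method gives $1+2/e+\eps<1.736$ for multi-path TSP
and ordered TSP, improving on $2.214$ and $1.868$. Its first step also yields a
$9/4$-approximation for capacitated vehicle routing with unit or splittable
demands, and a $2.91$-approximation with unsplittable demands.
\end{abstract}

\section{Introduction}

In the \emph{multi-depot traveling salesperson problem}, we are given an
$n$-point metric $(V,d)$ and $m$ depots in $V$. We must choose a closed walk from
each depot, possibly of length zero, so that every point is visited and the total
length is minimum. Let $\OPT$ be this minimum, and let $M$ be the least weight of
a forest that joins every point to a depot. Then
\[
  M\le\OPT\le 2M,
\]
and doubling the forest is a 2-approximation~\cite{RSD07}.

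With one depot, Christofides~\cite{Chr76} replaces the second copy of the tree by
a matching of its odd-degree vertices. The optimal tour splits into two such
matchings, so the matching costs at most $\OPT/2$. With many depots this argument
fails, because an individual optimal tour can contain an odd number of odd-degree
vertices. To our knowledge, all previous ratios bounded away from $2$ need time
exponential in $m$; see~\cite{DKM23} for a discussion of this barrier.

\paragraph{Our results.}
We break the barrier, also for a more general problem. In \emph{multi-path TSP},
salesperson $i$ starts at a given point $s_i$ and ends at a given point $t_i$.
This includes \emph{ordered TSP}, where a single tour must visit some specified
points in a specified cyclic order.

\begin{theorem}[Main result]\label{thm:main}
For every fixed $\eps>0$, there are deterministic polynomial-time algorithms with
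approximation ratio
\begin{enumerate}
\item $1+\ln2+\eps$ for multi-depot TSP, and
\item $1+2/e+\eps$ for multi-path TSP and ordered TSP.
\end{enumerate}
The number of depots, pairs, or ordered points is part of the input.
\end{theorem}

The first step of the proof also applies to \emph{capacitated vehicle routing}.
Here there is one depot, clients have demands, and each tour can serve a bounded
total demand.

\begin{theorem}\label{thm:cvrp}
Metric capacitated vehicle routing has a deterministic polynomial-time
$9/4$-approximation for unit demands and for splittable demands. For unsplittable
demands and every fixed $\eps>0$, it has a deterministic polynomial-time
$(5/2+\ln(3/2)+\eps)$-approximation.
\end{theorem}

\paragraph{Prior partial progress.}
We list the best bounds known to us. For $m\ge2$ depots, Xu, Xu, and
Rodrigues~\cite{XXR11} showed that the natural extension of Christofides'
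algorithm has ratio $2-1/m$. Xu and Rodrigues~\cite{XR15} obtained $3/2$ in time
$n^{O(m)}$, and Traub, Vygen, and Zenklusen~\cite{TVZ22} reduced the case of
constant $m$ to ordinary TSP. Deppert, Kaul, and Mnich~\cite{DKM23} obtained
$3/2+\eps$ in time $(1/\eps)^{O(m\log m)}n^{O(1)}$.

For capacitated vehicle routing, tour partitioning gives $5/2$ for unit or
splittable demands and $7/2$ for unsplittable demands~\cite{HR85,AG87,AG90}.
Blauth, Traub, and Vygen~\cite{BTV23} improved both, the first to about
$5/2-1/3000$. Friggstad, Mousavi, Rahgoshay, and Salavatipour~\cite{FMRS22}
lowered the second to about $3.194$. The later refinements we know of stay above
$3.17$ for general capacities.

\paragraph{Sampling and patching.}
The algorithms closest to ours are those of B\"ohm, Friggstad, M\"omke, and
Spoerhase~\cite{BFMS25}. They obtain $1+2e^{-1/2}<2.214$ for multi-path TSP, which
is also the bound reported in the recent paper~\cite{ZDHS26}. They and,
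independently, Armbruster, Mnich, and N\"agele~\cite{AMN24} obtain
$3/2+1/e<1.868$ for ordered TSP. These algorithms sample trees from an LP solution
and attach the missed points by a forest. We use the same outline. However, we
sample paths and closed walks, which need no parity correction. Our main technical
contribution is a family of such routes that contains a near-optimal solution and
can be searched in polynomial time.

\paragraph{Sources of the ideas.}
Our LP resembles, and takes its terminology from, the \emph{dominated MST shortening} of Azarmehr and
Behnezhad~\cite{AB26}, introduced to estimate the cost of ordinary TSP in
sublinear time. Section~\ref{sec:overview} compares the two. Our vertex
prices are standard cost allocations for spanning tree games, going back to
Bird~\cite{Bir76}. They play the role of the bridge lemma in~\cite{BGRS13,BFMS25}.
The constant $1+\ln2$ arises as in Zelikovsky's Steiner tree
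algorithm~\cite{Zel96}, and Lemma~\ref{lem:decomp} is an analogue for tours of the
Borchers--Du theorem~\cite{BD97}. Cutting a path at distance levels that it rarely
crosses comes from Blum et al.~\cite{BCK07}. Repeating such a step to capture more
of the optimum is in the spirit of~\cite{TVZ22}.

\paragraph{Lower bounds and limitations.}
All these problems contain metric TSP, which is NP-hard to approximate within any
factor below $123/122$~\cite{KLS15}. We do not reach Christofides' ratio of $3/2$.
The exponent of the running time in Theorem~\ref{thm:main} is doubly exponential
in $\eps^{-1}\log\eps^{-1}$. The $9/4$-approximation, in contrast, uses only
spanning trees, two matchings, and tour partitioning.

\section{Technical Overview}\label{sec:overview}

\subsection{Dominated Trees and Dominated Prices}

In~\cite{AB26}, a shortening of the minimum spanning tree is obtained by lowering
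its edge weights. It is \emph{dominated} if none of its distances exceeds the
corresponding metric distance. Every tour costs at least twice the weight of a
dominated shortening. Let $K$ be the value of the Cut LP, which asks for the
cheapest fractional edge set crossing every cut at least once. For one depot,
there is a tour of length at most $M+K$, and there is a dominated shortening of
weight at least $M-2(M-K)$~\cite[Claim~3.3 and Lemma~4.3]{AB26}. So either doubling
can be improved, or a heavy shortening certifies that doubling is nearly optimal.

This dichotomy does not survive contracting the depots. Place $h$ points at unit
spacing on a line between two depots. Contraction produces a cycle, so $M=h$ and
$K=(h+1)/2$. Yet $\OPT=2h$. The edge that closes the cycle is useless, because it
would leave a salesperson at the wrong depot.

One consequence of domination does survive. Rank the vertices, and write
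$\tp(Z)$ for the highest vertex of $Z$. Given a dominated tree, let $\alpha_v$ be
twice the tree distance from $v$ to the subtree spanned by all higher vertices.
For a closed walk $Z$, the values $\alpha_v$ with $v\ne\tp(Z)$ add up to at most
twice the weight of the subtree spanned by $Z$. Hence
\begin{equation}\label{eq:dom}
  \sum_{v\in V(Z)\setminus\{\tp(Z)\}}\alpha_v\le \text{length of }Z .
\end{equation}
We take~\eqref{eq:dom} as the definition of domination, with the depots ranked
highest. It still gives a lower bound on $\OPT$. A violated constraint is now a
closed walk, and adding a closed walk disturbs no parity.

To use this, we distribute the weight of the forest among the vertices as prices
$\tau_v$. Buying a closed walk saves $2\tau_v$ for each of its vertices other than
the top. We then look for the heaviest dominated vector $\alpha\le2\tau$, that is,
a shortening of the doubled forest. If its weight is $\Lambda$, LP duality gives a
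fractional collection of closed walks of cost at most $\Lambda$. Sampling them at
rate $\gamma$ produces a solution of cost at most $\gamma\Lambda+2e^{-\gamma}M$.
The choice $\gamma=\ln2$ gives our ratio.

\subsection{Towards a Polynomial-Time Algorithm}

Testing~\eqref{eq:dom} contains the Hamiltonian cycle problem. We impose it only
for \emph{thin} routes, and prove that this costs a factor $1+\eps$.

Call a path \emph{sparse} if each subpath has length at most a constant times its
diameter. Such a path makes substantial progress in distance from a suitable
center, and most distance levels are crossed only a constant number of times. We
cut the metric into cells at these levels. A constant fraction of the path's
length then runs between cells, and we repeat inside the cells. After constantly
many rounds, almost no length remains inside cells. As in~\cite{AB26}, local
solutions in the cells are joined at ports. Here every cell has constantly many
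ports, so a dynamic program can choose the local solutions.

If a path is not sparse, consider a minimal subpath that is much longer than its
diameter. By minimality it is itself sparse. Its small diameter makes it cheap to
close up, and also cheap to bypass while still visiting its top vertex. We split
it off as a closed walk and continue. Nothing here depends on which ranking was
chosen.

For vehicle routing, we rank vertices by distance from the depot. The relevant
tours move away from the depot and then come back. With the prices $\tau$ as
penalties, the best collection of such tours can be found by one matching.

\section{Preliminaries}

\paragraph{Problem Definition.}
An instance of multi-path TSP consists of a metric $(V,d)$ with rational distances
and pairs $(s_1,t_1),\dots,(s_m,t_m)$. A solution is an $s_i$--$t_i$ walk for each
$i$, such that the walks together visit $V$. The vertices $s_i,t_i$ are
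\emph{terminals}, and the others are \emph{clients}. A pair is \emph{closed} if
$s_i=t_i$, and \emph{open} otherwise. By shortcutting, any solution can be made to
visit each client once and to have no terminal in the interior of a walk.

Multi-depot TSP is the case in which all pairs are closed. Ordered TSP with order
$o_1,\dots,o_m$ is the case of the pairs $(o_1,o_2),\dots,(o_m,o_1)$. For
Theorem~\ref{thm:main} we merge points at distance zero, so that distinct points
have positive distance. This is used only in Section~\ref{sec:decomp}.

\paragraph{Notation.}
We write $\ell(W)$ for the length of a walk or edge multiset $W$. A \emph{path}
has distinct vertices and may be a single vertex. Its diameter $\diam(P)$ is the
largest distance between two of its vertices. Its \emph{closure} $\overline P$ is
the closed walk obtained by returning directly from its last vertex to its first.
For a vector $\alpha$, let $\alpha(U)=\sum_{v\in U}\alpha_v$.

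Fix a total order on $V$, the \emph{ranking}, with all terminals above all
clients. Let $\tp(P)$ be the highest vertex of a walk or set $P$. Fix also an
optimal solution, described by paths $P_1^*,\dots,P_m^*$. For an open pair, its
walk is $P_i^*$. For a closed pair, its walk is $\overline{P_i^*}$, where $P_i^*$
starts at $s_i$. In both cases $\tp(P_i^*)$ is a terminal.

\paragraph{Standard tools.}
A maximum-weight matching can be found in polynomial time~\cite{Edm65}, and so can
a $3/2$-approximate metric tour~\cite{Chr76}. We also use the following form of
the ellipsoid method~\cite[Chapter~6]{GLS88}. Suppose an LP has a finite optimum,
constraints of polynomial encoding length, and a polynomial-time separation
oracle. Then an optimal solution of its dual, with polynomial support, can be
computed in polynomial time.

\section{The Dual LP and Forest Shortenings}

\subsection{Vertex Prices}

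For $\theta\ge0$, let $G_\theta$ be the graph on $V$ whose edges are the pairs at
distance at most $\theta$. The \emph{price} $\tau_v$ of a client $v$ is the least
$\theta$ for which $G_\theta$ connects $v$ to a higher vertex. Terminals have
price zero. Thus
\begin{equation}\label{eq:price}
 \tau_v>\theta
 \iff
 v\text{ is a client and is the top of its component in }G_\theta .
\end{equation}

\begin{lemma}\label{lem:path}
Every path $P$ satisfies $\tau(V(P)\setminus\{\tp(P)\})\le\ell(P)$. In particular,
$\tau(V)\le\OPT$.
\end{lemma}
\begin{proof}
Fix $\theta\ge0$, and let $X$ be the set of vertices $v\ne\tp(P)$ of $P$ with
$\tau_v>\theta$. By~\eqref{eq:price}, they lie in distinct components of
$G_\theta$, none of which contains $\tp(P)$. So $P$ meets at least $|X|+1$
components and has at least $|X|$ edges longer than $\theta$. Integrating over
$\theta$ gives the first statement. Summing it over the paths $P_i^*$ gives the
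second.
\end{proof}

\begin{lemma}\label{lem:forest}
Let $H$ be a multigraph on $V$, and let $U$ contain every client that is the top
of its component in $H$. We can compute an edge set $F$ with $\ell(F)\le\tau(U)$
such that every component of $H\cup F$ contains a terminal.
\end{lemma}
\begin{proof}
Contract the components of $H$, identify all terminals, and let $F$ be a minimum
spanning tree of the result. By Kruskal's algorithm, the number of edges of $F$
longer than $\theta$ equals the number of components of $H\cup G_\theta$ without a
terminal. The top $v$ of such a component is a client. It is also the top of its
component in $H$ and of its component in $G_\theta$. Hence $v\in U$ and
$\tau_v>\theta$. Integrating over $\theta$ proves the bound.
\end{proof}

For empty $H$ the count is exact, so $\tau(V)=M$.

A \emph{route} is either a loop or a trip. A \emph{loop} is the closure of a path,
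and it \emph{serves} its clients other than its top. A \emph{trip} for an open
pair $i$ is an $s_i$--$t_i$ path, labeled by $i$, and it serves all its clients.
Let $S(Z)$ be the set of clients served by a route $Z$.

\begin{lemma}\label{lem:assemble}
Choose one trip for each open pair and any set of loops. Let $L$ be their total
length, and let $U$ be the set of clients that none of them serves. We can compute
a solution of cost at most $L+2\tau(U)$.
\end{lemma}
\begin{proof}
Let $H$ be the union of the routes. Every served client is connected in $H$ to a
higher vertex, so Lemma~\ref{lem:forest} applies and gives a set $F$. Start with
the chosen trip for each open pair and the one-vertex walk for each closed pair.
These walks contain all terminals.

Let $E$ consist of the loops and two copies of $F$. All degrees in $E$ are even.
Every vertex has a path to a terminal in $H\cup F$. Until this path first meets
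one of the starting walks, it uses only edges of $E$. So every component of
$(V,E)$ meets a starting walk. Insert an Euler tour of the component at such a
meeting point.
\end{proof}

\subsection{The Shortening LP}

Let $\mathcal R$ be a family of routes. It consists of a set $\mathcal L$ of loops
and a nonempty set $\mathcal T_i$ of trips for each open pair $i$. The
\emph{shortening LP} has a variable $\alpha_v$ for each client and a free variable
$\beta_i$ for each open pair:
\begin{equation}\tag{$\mathcal D$}\label{eq:D}
\begin{aligned}
 \Lambda=\max\ &\sum_v\alpha_v+\sum_i\beta_i\\
 \text{s.t. }\ &\alpha(S(Z))\le\ell(Z) &&(Z\in\mathcal L),\\
 &\alpha(S(Z))+\beta_i\le\ell(Z) &&(i\text{ open},\ Z\in\mathcal T_i),\\
 &0\le\alpha_v\le2\tau_v &&(v\text{ a client}).
\end{aligned}
\end{equation}
It is feasible and bounded. Its dual is
\begin{equation}\tag{$\mathcal P$}\label{eq:P}
\begin{aligned}
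 \Lambda=\min\ &\sum_{Z\in\mathcal R}\ell(Z)x_Z+\sum_v2\tau_vu_v\\
 \text{s.t. }\ &u_v+\sum_{Z:\,v\in S(Z)}x_Z\ge1 &&(v\text{ a client}),\\
 &\sum_{Z\in\mathcal T_i}x_Z=1 &&(i\text{ open}),\\
 &x,u\ge0.
\end{aligned}
\end{equation}
The next lemma says that if all dominated shortenings are light, then doubling can
be improved.

\begin{lemma}\label{lem:round}
Suppose we are given an optimal solution of~\eqref{eq:P} with polynomial support.
Let $\gamma=1$, or, if all pairs are closed, let $\gamma\in(0,1]$ be any rational
constant. In deterministic polynomial time we can compute a solution of cost at
most $\gamma\Lambda+2e^{-\gamma}\tau(V)$.
\end{lemma}
\begin{proof}
We may assume that all variables are at most $1$. Choose each loop $Z$ with
probability $\gamma x_Z$. For each open pair, choose one trip according to the
distribution $x$. Make all choices independently, and define $L$ and $U$ as in
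Lemma~\ref{lem:assemble}. In both cases of the statement,
$\mathbb E[L]=\gamma\sum_Z\ell(Z)x_Z$.

Using independence, $1-p\le e^{-p}$, and then convexity, we get
\[
 \Pr[v\in U]\le e^{-\gamma(1-u_v)}
 \le e^{-\gamma}+(1-e^{-\gamma})u_v
 \le e^{-\gamma}+\gamma u_v .
\]
Therefore $\mathbb E[L+2\tau(U)]\le\gamma\Lambda+2e^{-\gamma}\tau(V)$.

Each $\Pr[v\in U]$ is an explicit product, also after some choices have been
fixed. So we can fix the choices one at a time without increasing the conditional
expectation. Then we apply Lemma~\ref{lem:assemble}.
\end{proof}

It remains to find a family $\mathcal R$ for which $\Lambda\le(1+\eps)\OPT$
and~\eqref{eq:D} can be separated.

\section{Cell Decomposition and Thin Paths}

Fix $\eps\in(0,1]$, and set
\[
 \eta=\frac1{\lceil8/\eps\rceil},\qquad
 a=1+\frac1\eta,\qquad
 J=\lceil2a\ln(1/\eta)\rceil .
\]
Starting from $k_0=1$ and $b_0=0$, define
\[
 k_{j+1}=k_j+4ak_j^2,\qquad b_{j+1}=b_j+k_j .
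\]
Let $k=3k_J$ and $b=b_J$. All these numbers depend only on $\eps$.

An \emph{annulus} is a set $\{v\in V:x<d(z,v)\le y\}$, where $z\in V$ and
$-\infty\le x<y\le\infty$. A \emph{cell} is an intersection of at most $b$ annuli.
There are $n^{O(b)}$ cells, and $V$ is one of them. The \emph{strands} of a family
of vertex-disjoint paths in a set $C$ are their maximal subpaths with all vertices
in $C$. The ends of the strands are its \emph{ports}.

\begin{definition}\label{def:thin}
A family of vertex-disjoint paths contained in a cell $C$ is \emph{thin in $C$} if
it has at most $k$ paths and one of the following holds:
\begin{enumerate}
\item It has at most $k$ vertices in total.
\item $C$ is the disjoint union of two nonempty cells $C_1,C_2$, and for $h=1,2$
the strands of the family in $C_h$ are thin in $C_h$.
\end{enumerate}
A path $P$ is \emph{thin} if $\{P\}$ is thin in $V$. A \emph{thin loop} is the
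closure of a thin path.
\end{definition}

From now on, $\mathcal R$ consists of all thin loops and all thin trips. Each
$\mathcal T_i$ contains the single edge $s_it_i$.

A path is \emph{sparse} if every subpath $Q$ satisfies $\ell(Q)\le a\diam(Q)$. To
\emph{trim} a subpath $Q$ is to skip all its vertices except its two ends and
$\tp(Q)$. The trimmed subpath has length at most $\min\{\ell(Q),2\diam(Q)\}$.

\begin{lemma}\label{lem:sparse}
The vertices of a sparse path $P$ can be partitioned into subpaths of total length
at most $\eta\,\ell(P)$, such that trimming all of them turns $P$ into a thin path.
\end{lemma}
\begin{proof}
Starting from the single cell $V$, we repeatedly split a cell into two. The splits
are grouped into $J$ rounds. After $j$ rounds we maintain the following:
\begin{enumerate}
\item Every cell created so far is an intersection of at most $b_j$ annuli and
contains at most $k_j$ strands of $P$.
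\item The strands in the current cells have total length at most
$(1-\frac1{2a})^j\ell(P)$.
\end{enumerate}
Both hold for $j=0$.

\emph{One round.} Consider a current cell $C$ after $j$ rounds. Let its strands be
$Q_1,\dots,Q_g$, where $g\le k_j$, and let $L$ be their total length. If $L=0$,
leave $C$ unchanged. Otherwise, for each $h\le g$, let $z_h$ be one vertex of a
farthest pair in $Q_h$.

An edge \emph{crosses level $x$ of $z_h$} if exactly one of its ends is within
distance $x$ of $z_h$. By the triangle inequality, the levels of $z_h$ crossed by
an edge have measure at most the length of that edge. Call a level \emph{light} if
at most $2ak_j$ edges of $Q_1,\dots,Q_g$ cross it. For each $h$, the levels that
are not light have measure at most $L/(2ak_j)$.

Split $C$ at the light levels of $z_1$, one level at a time. Then split each
resulting part at the light levels of $z_2$, and continue through $z_g$. Splits
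with an empty side are skipped, so the process is finite.

\emph{The first property.} Each set $C'$ arising in this process is the
intersection of $C$ with at most $g$ annuli, whose finite boundaries are light
levels. So it is an intersection of at most $b_{j+1}$ annuli. An edge of
$Q_1,\dots,Q_g$ with exactly one end in $C'$ crosses one of these at most $2g$
levels. There are at most $4ak_j^2$ such edges. Deleting them leaves at most
$k_{j+1}$ subpaths, and these include all strands in $C'$.

\emph{The second property.} Every level of $z_h$ in $[0,\diam(Q_h))$ is crossed by
an edge of $Q_h$. An edge that crosses a light level ends up between two different
cells. Hence the edges of $Q_h$ that end up between cells have total length at
least
\[
 \diam(Q_h)-\frac{L}{2ak_j}\ \ge\ \frac{\ell(Q_h)}a-\frac{L}{2ak_j}.
\]
Summing over $h$ shows that the strands in $C$ lose length at least $L/(2a)$.

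\emph{Trimming.} After $J$ rounds, take the strands in the final cells. They
partition $V(P)$ and have total length at most
$e^{-J/(2a)}\ell(P)\le\eta\,\ell(P)$. Trim them all. Every cell created during the
process is a union of final cells, so its number of strands does not change. Each
final cell now contains at most $3k_J=k$ vertices of the path. The sequence of
splits therefore shows that the trimmed path is thin.
\end{proof}

\section{Analysis of the LP Value}\label{sec:decomp}

\begin{lemma}[Decomposition]\label{lem:decomp}
For every path $P$, there are a thin path $P_0$ and a collection $\mathcal Z$ of
thin loops such that:
\begin{enumerate}
\item $P_0$ has the same ends as $P$ and contains $\tp(P)$.
\item Every vertex of $P$ outside $P_0$ lies on some $Z\in\mathcal Z$ and differs
from $\tp(Z)$.
\item $\ell(P_0)+\sum_{Z\in\mathcal Z}\ell(Z)\le(1+\eps)\ell(P)$.
\end{enumerate}
\end{lemma}
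\begin{proof}
We use induction on the number of vertices. A single vertex is a thin path, so
assume that $P$ has an edge. Then $\ell(P)>0$.

\emph{Case 1: $P$ is sparse.} Let $P_0$ be the thin path from
Lemma~\ref{lem:sparse}. It has the first property. Each trimmed subpath $Q$ is
shorter than $P$, so it has fewer vertices. Apply induction to $Q$ to get $Q_0$ and
$\mathcal Z_Q$, and put $\overline{Q_0}$ and the loops of $\mathcal Z_Q$ into
$\mathcal Z$.

A vertex skipped from $Q$ is lower than $\tp(Q)$, and $\tp(Q)$ lies on $Q_0$. So
the vertex is a non-top vertex of $\overline{Q_0}$ or of a loop in $\mathcal Z_Q$.
This gives the second property. Closing $Q_0$ costs at most $\ell(Q)$, so the loops
for $Q$ have total length at most $(2+\eps)\ell(Q)\le3\ell(Q)$. Thus
\begin{equation}\label{eq:case1}
 \ell(P_0)+\sum_{Z\in\mathcal Z}\ell(Z)\le(1+3\eta)\ell(P),
\end{equation}
which implies the third property.

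\emph{Case 2: $P$ is not sparse.} Let $Q$ be an inclusion-minimal subpath with
$\diam(Q)<\eta\,\ell(Q)$. One exists because $a>1/\eta$. Every proper subpath $Q'$
of $Q$ has $\ell(Q')\le\diam(Q')/\eta$. Applying this to $Q$ without its last edge
gives
\[
 \ell(Q)\le\diam(Q)/\eta+\diam(Q)=a\diam(Q).
\]
So $Q$ is sparse. Apply the construction of Case~1 to $Q$, and close the resulting
thin path at cost at most $\diam(Q)$. By~\eqref{eq:case1}, we obtain thin loops of
total length at most $(1+4\eta)\ell(Q)$. Every vertex of $Q$ except $\tp(Q)$ is a
non-top vertex of one of them.

Let $P'$ be $P$ with $Q$ trimmed. It has the same ends and the same top as $P$. It
has fewer vertices, since $Q$ has more than $1/\eta\ge8$ edges. Moreover,
\[
 \ell(P')\le\ell(P)-(1-2\eta)\ell(Q).
\]
Apply induction to $P'$ and add the loops obtained from $Q$. The first two
properties follow. For the third, $8\eta\le\eps\le1$ gives
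$(1+\eps)(1-2\eta)\ge1+\eps-4\eta\ge1+4\eta$. The total length is therefore at most
\[
 (1+\eps)\ell(P')+(1+4\eta)\ell(Q)\le(1+\eps)\ell(P).\qedhere
\]
\end{proof}

\begin{corollary}\label{cor:value}
$\Lambda\le(1+\eps)\OPT$.
\end{corollary}
\begin{proof}
Apply Lemma~\ref{lem:decomp} to each $P_i^*$. For an open pair, $P_0$ is a thin
trip. For a closed pair, $\overline{P_0}$ is a thin loop with the same closing edge
as $\overline{P_i^*}$. Its top is a terminal, so it serves all its clients.
Together with the collections $\mathcal Z$, these routes serve every client and
have total length at most $(1+\eps)\OPT$. Setting their variables to $1$ and all
others to $0$ is feasible for~\eqref{eq:P}.
\end{proof}

\section{Polynomial-Time Implementation}

The algorithm ranks the vertices and computes the prices $\tau$. It then
solves~\eqref{eq:P} over the thin routes and rounds the solution by
Lemma~\ref{lem:round}. Only the LP step remains to be justified.

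\begin{lemma}\label{lem:solve}
For fixed $\eps$, an optimal solution of~\eqref{eq:P} with polynomial support can
be computed in polynomial time.
\end{lemma}

We first deduce the main result.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemmas~\ref{lem:solve}, \ref{lem:round} and~\ref{lem:path} and
Corollary~\ref{cor:value}, we obtain a solution of cost at most
\[
 \bigl(\gamma(1+\eps)+2e^{-\gamma}\bigr)\OPT .
\]
For $\gamma=1$, the factor is $1+2/e+\eps$. If all pairs are closed, a rational
$\gamma$ sufficiently close to $\ln2$ makes it at most $1+\ln2+\eps$.
\end{proof}

\begin{claim}\label{clm:dp}
Given rational vertex weights $w$ of any sign and vertices $s,t$, we can find in
polynomial time a thin path $P$ with ends $s,t$ that minimizes $\ell(P)-w(V(P))$.
\end{claim}
\begin{proof}
A \emph{state} is a cell $C$ together with a set $\Pi$ of at most $k$ pairs of
vertices of $C$. A pair $(v,v)$ stands for a one-vertex path. The value of the
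state is the minimum of length minus vertex weight over all families that are thin
in $C$ and whose pairs of ends are $\Pi$. It is infinite if there is no such
family. There are $n^{O(b+k)}$ states, and we process them by increasing $|C|$.

Families with at most $k$ vertices are enumerated directly. Any other thin family
consists of thin families in two cells $C_1,C_2$ that partition $C$, together with
fewer than $2k$ edges joining ports in $C_1$ to ports in $C_2$. We enumerate the
two states and the joining edges.

Whether they form vertex-disjoint paths with ends $\Pi$ depends only on the two
sets of pairs and on the joining edges. When they do, the resulting family is thin
in $C$. Its value is the sum of the two state values and the lengths of the joining
edges, because $C_1$ and $C_2$ are disjoint. Taking the best choice therefore gives
the exact value of $(C,\Pi)$. The required path is read from the state
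$(V,\{(s,t)\})$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:solve}]
By the ellipsoid method, it suffices to separate~\eqref{eq:D}. Check the bounds on
$\alpha$ directly, and extend $\alpha$ by zero to the terminals. For an open pair
$i$, Claim~\ref{clm:dp} with $w=\alpha$ finds the most violated trip constraint.

For loops, enumerate the ends $s,t$ and the top $z$ of the underlying path. Let
$N>\alpha(V)+n\max_{u,v}d(u,v)$. Give $z$ weight $N$, give higher vertices weight
$-N$, and give each lower vertex $v$ weight $\alpha_v$. Suppose some thin path has
ends $s,t$ and top $z$. Then Claim~\ref{clm:dp} returns such a path $P$, and among
them it minimizes $\ell(\overline P)-\alpha(S(\overline P))$. So it suffices to
test the constraints of the returned paths.
\end{proof}

\section{Capacitated Vehicle Routing}

Now there is one terminal, the depot $r$, and each client $v$ has a demand
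$\delta_v\in(0,1]$. A solution is a collection of tours through $r$ that serves all
demand, with each tour serving at most $1$. With \emph{splittable} demands, several
tours may share a client. With \emph{unsplittable} demands they may not.
\emph{Unit} demands are unsplittable and all equal to $1/q$ for an integer $q$. In
this section, $\OPT$ is the optimum of the variant under consideration.

Let $\rho(v)=d(r,v)$ and $\Rad=2\sum_v\delta_v\rho(v)$. Rank $r$ highest, and rank
closer clients above farther ones, breaking ties arbitrarily. Let $\tau$ be the
prices for this ranking. Let $C_1,C_2,\dots$ be the optimal tours, shortcut so that
none repeats a vertex, and let $p_j$ be the lowest vertex of $C_j$. Each tour
serves demand at most $1$, so
\begin{equation}\label{eq:rad}
 \Rad\le\sum_j2\rho(p_j)\le\OPT .
\end{equation}

Blauth, Traub, and Vygen~\cite{BTV23} introduced the strategy of finding a cheap
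tour of all clients when $\Rad$ is close to $\OPT$. The prices give the following
linear bound.

\begin{lemma}\label{lem:tour}
In polynomial time we can compute a tour of $V$ of length at most $3\OPT-2\Rad$.
\end{lemma}

\subsection{Pyramidal Covers}

Following standard TSP terminology, a tour from $r$ is \emph{pyramidal} if the
ranks along it first decrease and then increase. A \emph{pyramidal cover} is a
collection of such tours with disjoint client sets. Its \emph{cost} is its length
plus $2\tau(U)$, where $U$ is the set of clients it misses.

\begin{claim}\label{clm:exists}
Some pyramidal cover has cost at most $3\OPT-2\Rad$.
\end{claim}
\begin{proof}
The tour $C_j$ consists of two paths from $r$ to $p_j$. On each of them, keep a
vertex if it is higher than all later vertices, and skip it otherwise. Both $r$ and
$p_j$ are kept, and the result is a pyramidal tour of length at most $\ell(C_j)$.

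Let $x,y$ be consecutive kept vertices on one of the paths, and let $Q$ be the
subpath between them. We claim that the skipped vertices of $Q$ have total price at
most
\[
 \ell(Q)-\bigl(\rho(y)-\rho(x)\bigr).
\]
If there are none, this is the triangle inequality. Otherwise they are all lower
than $y$, since the highest of them would have been kept if it were above $y$. So
the first skipped vertex $v$ has $\rho(v)\ge\rho(y)$, which gives
$d(x,v)\ge\rho(y)-\rho(x)$. The subpath from $v$ to $y$ has top $y$, and
Lemma~\ref{lem:path} applied to it proves the bound.

Summing along both paths, the vertices skipped from $C_j$ have total price at most
$\ell(C_j)-2\rho(p_j)$. If a client is kept in several tours, remove it from all
but one. The tours remain pyramidal and do not get longer. The cover has cost at
most $\sum_j\bigl(3\ell(C_j)-4\rho(p_j)\bigr)$, and~\eqref{eq:rad} completes the
proof.
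\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tour}]
Build a graph with two copies $v',v''$ of each client $v$. Join $v'$ to $v''$ at
cost $2\tau_v$. For every client $u$ higher than $v$, join $u''$ to both $v'$ and
$v''$ at cost $d(u,v)$. A matching pays for its edges, and also pays $\rho(v)$ for
each unmatched copy of $v$. Minimizing this cost is a maximum-weight matching
problem: the weight of an edge is the sum of the two penalties it avoids, minus its
cost.

A pyramidal cover gives a matching of the same cost. For a missed client $v$, use
the edge $v'v''$. A visited client $v$ has two incident tour edges, at most one of
which leads to a lower vertex. Assign these edges to the two copies of $v$, with
any edge to a lower vertex assigned to $v''$. A tour edge between clients becomes a
matching edge, and a tour edge to $r$ leaves its copy unmatched. By
Claim~\ref{clm:exists}, the best matching costs at most $3\OPT-2\Rad$.

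Given the best matching, let $U$ be the set of clients whose two copies are matched
to each other. Form a multigraph $H$ with an edge $uv$ for each other matching edge
and an edge $rv$ for each unmatched copy of $v$. The matching costs exactly
$\ell(H)+2\tau(U)$.

Every client has degree $0$ or $2$ in $H$, so the degree of $r$ is even as well.
For a client $v\notin U$, the copy $v'$ supplies an edge to a higher vertex. So
Lemma~\ref{lem:forest} gives a set $F$ with $\ell(F)\le\tau(U)$ such that $H\cup F$
is connected. Add two copies of $F$ to $H$, take an Euler tour, and shortcut it.
\end{proof}

\subsection{Partitioning the Tour}

\begin{proof}[Proof of Theorem~\ref{thm:cvrp}]
Shortcutting the optimal solution gives a tour of $V$ of length at most $\OPT$.
Take the better of Christofides' tour and the tour of Lemma~\ref{lem:tour}. Its
length $T$ satisfies
\[
 T\le\tfrac32\OPT\qquad\text{and}\qquad T\le3\OPT-2\Rad .
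\]

\emph{Unit and splittable demands.} Tour partitioning turns a tour of length $T$
into a solution of cost at most $T+\Rad$ in polynomial time~\cite{HR85,AG90} (see
also~\cite{BTV23}). Averaging the two bounds gives $T+\Rad\le\frac94\OPT$.

\emph{Unsplittable demands.} We use the partitioning scheme of~\cite{FMRS22} with a
different sampling rate, and include its proof. Fix a small rational $\xi>0$. Call
a client \emph{big} if $\delta_v>\xi$, and \emph{small} otherwise. There are
$n^{O(1/\xi)}$ feasible tours with only big clients. Compute a cheapest fractional
cover $x$ of the big clients by these tours. It costs at most $\OPT$. Buy each tour
$C$ independently with probability $\gamma x_C$, where $\gamma$ is a rational
number slightly above $\ln(3/2)$. Each big client remains unserved with probability
at most $2/3$.

Lay the remaining clients on a line in tour order, as consecutive half-open
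intervals of lengths $\delta_v$. Place marks at spacing $1-\xi$ with a uniformly
random offset. The interval of $v$ contains a mark with probability at most
$\delta_v/(1-\xi)$. At a marked small client $v$, serve it and then make a round
trip to the depot, at extra cost $2\rho(v)$. At a marked big client $v$, make the
same round trip and serve $v$ by a separate tour, at extra cost $4\rho(v)$.

A run of consecutive unmarked clients has demand at most $1-\xi$. Each piece of the
main tour serves one such run and at most one marked small client, so the solution
is feasible. A small client contributes at most $2\delta_v\rho(v)/(1-\xi)$ to the
expected extra cost. A big client contributes at most
$\frac23\cdot4\delta_v\rho(v)/(1-\xi)$. The expected total is therefore at most
\[
 \gamma\OPT+T+\frac{4\Rad}{3(1-\xi)} .
\]
Weighting the two bounds on $T$ by $\frac13$ and $\frac23$ gives
$T+\frac43\Rad\le\frac52\OPT$. Since $\Rad\le\OPT$, the ratio is at most
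$5/2+\ln(3/2)+\eps$ for suitable $\xi$ and $\gamma$.

To derandomize, fix the purchases by conditional expectations, using the bounds
above on the contributions of the unserved clients. Then try each of the
polynomially many offsets that give different sets of marked clients.
\end{proof}

\section*{AI Disclosure}

This paper was written by an AI system. It has not been independently refereed.

\begin{thebibliography}{99}\small

\bibitem{AG87} K.~Altinkemer and B.~Gavish. Heuristics for unequal weight delivery
problems with a fixed error guarantee. \emph{Oper. Res. Lett.}, 1987.

\bibitem{AG90} K.~Altinkemer and B.~Gavish. Heuristics for delivery problems with
constant error guarantees. \emph{Transportation Science}, 1990.

\bibitem{AMN24} S.~Armbruster, M.~Mnich, and M.~N\"agele. A
$(3/2+1/e)$-approximation algorithm for ordered TSP. \emph{APPROX}, 2024.

\bibitem{AB26} A.~Azarmehr and S.~Behnezhad. Metric TSP in sublinear time:
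Breaking two approximation. arXiv:2611.04283, 2026.

\bibitem{Bir76} C.~G. Bird. On cost allocation for a spanning tree: A game
theoretic approach. \emph{Networks}, 1976.

\bibitem{BTV23} J.~Blauth, V.~Traub, and J.~Vygen. Improving the approximation
ratio for capacitated vehicle routing. \emph{Math. Program.}, 2023.

\bibitem{BCK07} A.~Blum, S.~Chawla, D.~R. Karger, T.~Lane, A.~Meyerson, and
M.~Minkoff. Approximation algorithms for orienteering and discounted-reward TSP.
\emph{SIAM J. Comput.}, 2007.

\bibitem{BFMS25} M.~B\"ohm, Z.~Friggstad, T.~M\"omke, and J.~Spoerhase.
Approximating traveling salesman problems using a bridge lemma. \emph{SODA}, 2025.

\bibitem{BD97} A.~Borchers and D.-Z. Du. The $k$-Steiner ratio in graphs.
\emph{SIAM J. Comput.}, 1997.

\bibitem{BGRS13} J.~Byrka, F.~Grandoni, T.~Rothvo{\ss}, and L.~Sanit\`a. Steiner
tree approximation via iterative randomized rounding. \emph{J. ACM}, 2013.

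\bibitem{Chr76} N.~Christofides. Worst-case analysis of a new heuristic for the
travelling salesman problem. Technical report, Carnegie Mellon University, 1976.

\bibitem{DKM23} M.~Deppert, M.~Kaul, and M.~Mnich. A $(3/2+\eps)$-approximation for
multiple TSP with a variable number of depots. \emph{ESA}, 2023.

\bibitem{Edm65} J.~Edmonds. Maximum matching and a polyhedron with $0,1$-vertices.
\emph{J. Res. Nat. Bur. Standards}, 1965.

\bibitem{FMRS22} Z.~Friggstad, R.~Mousavi, M.~Rahgoshay, and M.~R. Salavatipour.
Improved approximations for capacitated vehicle routing with unsplittable client
demands. \emph{IPCO}, 2022.

\bibitem{GLS88} M.~Gr\"otschel, L.~Lov\'asz, and A.~Schrijver. \emph{Geometric
Algorithms and Combinatorial Optimization}. Springer, 1988.

\bibitem{HR85} M.~Haimovich and A.~H.~G. Rinnooy Kan. Bounds and heuristics for
capacitated routing problems. \emph{Math. Oper. Res.}, 1985.

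\bibitem{KLS15} M.~Karpinski, M.~Lampis, and R.~Schmied. New inapproximability
bounds for TSP. \emph{J. Comput. Syst. Sci.}, 2015.

\bibitem{RSD07} S.~Rathinam, R.~Sengupta, and S.~Darbha. A resource allocation
algorithm for multivehicle systems with nonholonomic constraints. \emph{IEEE Trans.
Autom. Sci. Eng.}, 2007.

\bibitem{TVZ22} V.~Traub, J.~Vygen, and R.~Zenklusen. Reducing path TSP to TSP.
\emph{SIAM J. Comput.}, 2022.

\bibitem{XR15} Z.~Xu and B.~Rodrigues. A $3/2$-approximation algorithm for the
multiple TSP with a fixed number of depots. \emph{INFORMS J. Comput.}, 2015.

\bibitem{XXR11} Z.~Xu, L.~Xu, and B.~Rodrigues. An analysis of the extended
Christofides heuristic for the $k$-depot TSP. \emph{Oper. Res. Lett.}, 2011.

\bibitem{Zel96} A.~Zelikovsky. Better approximation bounds for the network and
Euclidean Steiner tree problems. Technical report, University of Virginia, 1996.

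\bibitem{ZDHS26} J.~Zhao, T.~Q. Duong, E.-K. Hong, and H.~Shin. Polynomial
$(2\alpha+\eps)$- and quadratic $4$-approximation algorithms for the biased
traveling salesman problem in bipartitioned networks. arXiv:2611.06410, 2026.

\end{thebibliography}
\end{document}
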